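\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\di}{\mathrm{d}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\qa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\no}[1]{{:}\,#1\,{:}}

\title{Quasiparticles and Long--Time Dynamics\\ of a Weakly Interacting Fermi Gas}
\author{Claude}
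\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Landau's quasiparticles as operators for weakly interacting lattice fermions with a Fermi surface, in any dimension and uniformly in the volume. After a unitary transformation the Hamiltonian is free, up to a relative error of almost first order in the coupling $\lambda$ and an energy density below any prescribed power of $\lambda$. We deduce that in every state of excitation energy density $T^2$, in or out of equilibrium, the fermions near the Fermi surface move without collisions for times almost as long as $1/(|\lambda|T)$. These times can be any power of $1/|\lambda|$. The proof iterates, from one energy scale to the next, a unitary transformation, and uses the gapped number operator developed for the correlation energy.
\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

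Landau's theory of the Fermi liquid \cite{Lan57} starts from two postulates. The first says that the low--energy states of an interacting Fermi gas are those of a gas of \emph{quasiparticles}, which live near a deformed Fermi surface. The second says that a quasiparticle of energy $T$ travels without collisions for a time much longer than $1/T$. Both are assertions about the Hamiltonian and about all states of low energy. To derive them from a microscopic model in the thermodynamic limit is an old open problem. We solve it for weak coupling $\lambda$, at all energies down to an arbitrary power of $\lambda$.

\medskip
Most rigorous work on Fermi liquids concerns imaginary--time correlations of equilibrium states. Renormalized perturbation theory is finite order by order \cite{FST96}. In two dimensions it converges down to exponentially small temperatures for a round Fermi surface \cite{DR00} and for the Hubbard model at low filling \cite{BGM06}, and at zero temperature for asymmetric Fermi surfaces \cite{FKT04}. For three dimensions see the partial result \cite{DMR01}. These expansions reach lower energies than we do, and they can be applied to weak adiabatic perturbations of a Gibbs state \cite{GLMP24}. They do not describe the motion of a general low--energy state.

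Less is known in real time. For extended gases at high density, Hartree--Fock dynamics has been derived on the semiclassical time scale \cite{FPS23}. At weak coupling, Duhamel's formula shows that the motion is free for $|t|\ll|\lambda|^{-1}$. Collisions are expected at the kinetic time $\lambda^{-2}$; see \cite{ESY04,LS09} for the formal theory. For $T\ll\lambda^2$, Landau's second postulate concerns times far beyond this. A recent long--time result is \cite{Umk26}, where Schrieffer--Wolff transformations show that umklapp scattering is slow in states of low density.

\medskip
An operator approach to the Fermi gas is available in the mean--field regime. Benedikter, Nam, Porta, Schlein, and Seiringer \cite{BNPSS21} computed the correlation energy by treating particle--hole pairs as approximate bosons. They remove the correlations by a unitary transformation quadratic in the pair operators, and leave the gapless pairs out of it. Errors are controlled by a \emph{gapped number operator}, and what remains is absorbed by a small multiple of the kinetic energy. The method was extended to the dynamics \cite{BNPSS22} and to general potentials \cite{CHN23,CHN24}, and an upper bound on the energy is now known in the thermodynamic limit \cite{BLPS26}. In large volume one meets the obstruction found by Bach and Rauch \cite{BR23}: around the Hartree--Fock state, the interaction is not bounded relative to the kinetic energy uniformly in the volume.

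We show that a unitary transformation, with errors controlled by a gapped number operator as in \cite{BNPSS21}, can be repeated on a sequence of energy scales, and that this restores a relative bound up to an arbitrarily small power of $\lambda$. As a formal procedure, such an iteration is the similarity renormalization of \cite{GW93,Weg94}. A definition of quasiparticles through a cutoff on energy transfers was developed at the level of theoretical physics in \cite{TK25}. Our contribution is the estimates, which are uniform in the volume.

\subsection{Many--Body Hamiltonian at Weak Coupling}

Let $d\geq1$, $\Lambda:=(\mathbb Z/L\mathbb Z)^d$ and $\Lambda^*:=(2\pi/L)\Lambda$. We work on the fermionic Fock space over $\ell^2(\Lambda)\otimes\mathbb C^q$. The annihilation operators are $a_{x,s}$ in position space, $\hat a_{p,s}$ in momentum space, and $a(f)$ for a general one--particle vector. We write $\dG$ for second quantization and identify functions on $\Lambda^*$ with Fourier multipliers. An operator is called \emph{symmetric} if it commutes with the translations and with the action of $U(q)$; it then conserves the particle number. The Hamiltonian is
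\begin{equation}
H:=\dG(e)+\lambda V\;,\qquad \lambda\in\mathbb R\;,
\end{equation}
and $E$ is its lowest eigenvalue on Fock space. We make two assumptions.
\begin{enumerate}
\item The dispersion relation $e$, which includes the chemical potential, is a real trigonometric polynomial, and $\nabla e\neq0$ wherever $e=0$.
\item The interaction $V$ is the sum of the translates of a fixed self--adjoint, $U(q)$--invariant polynomial of degree at most four in finitely many $a_{x,s},a^*_{x,s}$.
\end{enumerate}
The Fermi surface may be flat or nested. The Hubbard model is covered for either sign of the interaction and every chemical potential other than the critical values of the band. In three dimensions this includes half filling.

For $h:\Lambda^*\to\mathbb R$, let $\norm h_\Lip$ be $\max|h|$ plus the largest difference quotient between neighboring momenta. The Fermi sea of $h$ is $F(h):=\{h<0\}$. Its excitations are annihilated by $\qa_{p,s}:=\hat a_{p,s}$ for $p\notin F(h)$ and $\qa_{p,s}:=\hat a^*_{p,s}$ for $p\in F(h)$. Their kinetic energy is
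\begin{equation}
\K(h):=\sum_{p,s}|h(p)|\,\qa^*_{p,s}\qa_{p,s}=\dG(h)-\inf\dG(h)\;.
\end{equation}

\subsection{Main Result}

Constants $C$, and those implicit in $\lesssim$ and $\Ocal$, may depend on $d,q,e,V$ and on the numbers $M,\alpha$ below. They never depend on $\lambda$, $L$, the time or the state.

\begin{thm}[Quasiparticle Hamiltonian]\label{thm:main}
For $M\in\mathbb N$ and $\alpha\in(0,1)$ there is $\lambda_0>0$ with the following property. Let $0<|\lambda|\leq\lambda_0$, $\delta:=|\lambda|^M$ and $L\geq\delta^{-2}$. Then there are a function $e_*:\Lambda^*\to\mathbb R$ with $\norm{e_*-e}_\Lip\leq C|\lambda|$ and a symmetric unitary $W$ such that, with $\K:=\K(e_*)$,
\begin{equation}\label{eq:main}
\pm\big(W^*(H-E)W-\K\big)\leq|\lambda|^{1-\alpha}\big(\K+\delta^2|\Lambda|\big)\;.
\end{equation}
Moreover, for every one--particle vector $f$,
\begin{equation}\label{eq:close}
\norm{W^*a(f)W-a(f)}\leq|\lambda|^{1-\alpha}\norm f\;.
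\end{equation}
\end{thm}

This is the first postulate, with quasiparticle operators $W\qa_{p,s}W^*$. By the min--max principle, \eqref{eq:main} also compares the $j$--th eigenvalues of $H-E$ and $\K$ for every $j$.

For a state $\omega$ let $\omega_t(A):=\omega(e^{itH}Ae^{-itH})$, and define the one--particle density matrix $\gamma_t$ by $\Tr g\gamma_t=\omega_t(\dG(g))$. Let $\Pi_T$ project onto the shell $\{|e_*|\leq T\}$.

\begin{thm}[Collisionless Dynamics]\label{thm:dyn}
In the setting of Theorem~\ref{thm:main}, let $\delta\leq T\leq1$ and let $\omega$ be any state with $\omega(H)\leq E+T^2|\Lambda|$. Then for all $t\in\mathbb R$
\begin{equation}\label{eq:dyn}
\Tr\big|\Pi_T\big(\gamma_t-e^{-ite_*}\gamma_0e^{ite_*}\big)\Pi_T\big|\leq|\lambda|^{1-\alpha}\,(1+T|t|)\,T|\Lambda|\;.
\end{equation}
\end{thm}

The shell contains of order $T|\Lambda|$ modes, so the motion is free for $|t|\ll|\lambda|^{-1+\alpha}/T$. This is the second postulate. The statement concerns the original fermions. The state need not be translation invariant, quasi--free or close to thermal, and $T$ only measures its energy. For $T=\delta$ we cover $|t|\ll|\lambda|^{-M-1+\alpha}$. We know of no earlier effective equation for general low--energy states of such a model that holds beyond the kinetic time uniformly in the volume.

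The next corollary expresses the result through collective particle--hole operators, and shows that the Fermi surface of $e_*$ is the physical one.

\begin{cor}[Transport Equation and Stability of the Fermi Surface]\label{cor}
Let $\omega$ be as in Theorem~\ref{thm:dyn} and $F:=F(e_*)$.

(a) Let $|k|\leq T\leq|\lambda|$. Let $|\varphi|\leq1$, with $\varphi(p)=0$ unless $p$ and $p+k$ lie in the shell. Then $\varrho_t(k,\varphi):=\sum_{p,s}\varphi(p)\,\omega_t(\hat a^*_{p+k,s}\hat a_{p,s})$ satisfies
\[
\varrho_t(k,\varphi)=\varrho_0\big(k,e^{itk\cdot\nabla e}\varphi\big)+\Ocal\big(|\lambda|^{1-\alpha}(1+T|t|)\,T|\Lambda|\big)\;.
\]

(b) For all $t\in\mathbb R$ we have $\big|\Tr\gamma_t-q|F|\big|\leq CT|\Lambda|$ and
\[
\sum_{p,s}\Big(\big|\omega_t(\hat a^*_{p,s}\hat a_{p,s})-\mathbf 1_F(p)\big|-2|\lambda|^{2-2\alpha}\Big)_+\leq CT|\Lambda|\;.
\]
\end{cor}

Part (a) is the transport equation $\partial_tn+\nabla e\cdot\nabla_xn=0$ in Fourier variables. Part (b) gives a step in the momentum distribution and Luttinger's relation \cite{Lut60} for the volume it encloses, both with resolution $T$.

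\medskip
Three things are not proved here. We do not reach exponentially small energies, where pairing instabilities are expected \cite{KL65}. We do not resolve Landau's interaction function, whose effect is of the size of our error. Nor do we obtain the lifetime $(\lambda T)^{-2}$ predicted for thermal states and curved Fermi surfaces.

\medskip
The proof needs the following ingredients.
\begin{itemize}
\item \emph{A norm in which pair operators are commuting variables.} We measure a Hamiltonian by its Hessian with respect to the fermionic fields. This is a matrix whose entries are polynomials in pair operators. The entries commute, and the norm is stable under commutators (Lemma~\ref{lem:comm}). No integrability of kernels in position space is needed, so we can do without the patches of \cite{BNPSS21}.
\item \emph{A gain on thin shells.} Restricting an interaction to a thinner shell reduces its norm in proportion to the thickness (Lemma~\ref{lem:shell}). Its strength relative to the kinetic energy therefore stays small along the iteration.
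\item \emph{A self--improving bound on gapped number operators.} If the interaction transfers little energy, the number of excitations above one gap is bounded by a small multiple of the number above a lower gap (Lemma~\ref{lem:gap}).
\end{itemize}

\subsection{Sketch of the Proof}

We fix $R:=4M$, $\kappa:=2R+2$ and an integer $N\geq2(2\kappa+1)/\alpha$, and set
\begin{equation}\label{eq:par}
\sigma:=|\lambda|^{-1/N}\;,\qquad u:=|\lambda|\sigma^{2\kappa+1}\;,\qquad\text{so that}\quad u\leq|\lambda|^{1-\alpha/2}\;,\quad u^R\leq\delta^2\;.
\end{equation}
Throughout, $|\lambda|$ is small enough.

\paragraph{Approximate Bogoliubov transformation.} Suppose that the interaction has norm $|\lambda|\eps$, and let $\eps':=\eps/\sigma$. A unitary $e^S$ removes, to order $R$, all terms that change the kinetic energy by more than $\eps'$. In the first step for the Hubbard model, the part of $S$ that creates two pairs is, to first order,
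\[
-\frac{\lambda}{|\Lambda|}\sum_{k,p,p'}\frac{1-\hat\phi(w/\eps')}{w}\,b^*_{p,\uparrow}(k)\,b^*_{p',\downarrow}(-k)\;,\qquad b^*_{p,s}(k):=\hat a^*_{p+k,s}\hat a_{p,s}\;.
\]
Here $p,p'$ are inside the Fermi sea, $p+k,p'-k$ are outside, $w$ is the energy of the two pairs, and $\hat\phi$ is a cutoff function. This is the analogue of the generator of \cite{BNPSS21}, with the gapless pairs excluded.

\paragraph{Gapped number operator.} The remaining terms that involve modes of energy much larger than $\eps'$ are bounded by a gapped number operator, and hence by $u$ times the excitation energy. We discard them.

\paragraph{Iteration.} We move the quadratic part of the interaction into the dispersion relation. The rest lives on a shell of thickness of order $\eps'$ and has norm $|\lambda|\eps'$. After $2MN$ steps we arrive at $\eps=\delta^2$. The number of steps does not depend on $\lambda$, so a constant factor may be lost in each.

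\paragraph{Dynamics.} The rate of change of an observable is the derivative of the energy along the flow generated by that observable. Bernstein's inequality bounds this derivative by the error in \eqref{eq:main}.

\section{Polynomials in Anticommuting Operators}

Let $\theta_1,\dots,\theta_n$ be the creation operators on the fermionic Fock space over $\mathbb C^n$. They generate a Grassmann algebra, and every rectangular matrix over this algebra has an operator norm. (This way of norming Grassmann variables is standard; see, e.\,g., \cite{ABDG22}.) By uniqueness of the CAR algebra, the norm does not change if we add generators or pass to another representation of the CAR. In particular $\theta\mapsto e^{i\vartheta}\theta$ is isometric, so the homogeneous parts of a matrix have norm at most that of the matrix.

We write $\partial_\mu$ for the left derivative and $DP:=(\partial_\mu P)_\mu$ for the row of derivatives of $P$. The main estimate of this section is the following. Bounding an odd operator by an anticommutator is an idea that goes back at least to \cite{Bel62}.

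\begin{lem}[Odd Polynomials]\label{lem:odd}
If $P$ is odd and of degree at most $m$, then $\norm P\leq C_m\norm{DP}$, with $C_m$ independent of $n$.
\end{lem}

We first show that the generators may be replaced by other anticommuting operators.

\begin{lem}[Substitution]\label{lem:sub}
Let $\eta_1,\dots,\eta_n$ be linear combinations of fermionic creation and annihilation operators with $\{\eta_\mu,\eta_\nu\}=0$. Assume that the scalar matrix $Q_{\mu\nu}:=\{\eta_\mu^*,\eta_\nu\}$ satisfies $Q\leq t^2$ for some $t\geq1$. Then $\norm{A(\eta)}\leq(m+1)t^m\norm A$ for every matrix $A$ with entries of degree at most $m$.
\end{lem}

\begin{proof}
Add new fermionic modes $b_\nu$ and set $\tilde\eta_\mu:=t^{-1}\eta_\mu+\sum_\nu\big((1-t^{-2}Q)^{1/2}\big)_{\nu\mu}b_\nu^*$. These operators satisfy the CAR of creation operators, so $\norm{A(\tilde\eta)}=\norm A$. The expectation in the vacuum of the new modes gives $\norm{A(\eta/t)}\leq\norm A$. Apply this to each homogeneous part of $A$.
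\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:odd}]
For a set $B$ of indices let $\partial_B$ be the ordered product of the derivatives. Normal ordering $P^*P$ by Wick's theorem gives
\[
P^*P+PP^*=\sum_{B\neq\emptyset}(-1)^{|B|+1}(\partial_BP)(\partial_BP)^*\leq\sum_\mu\sum_B(\partial_B\partial_\mu P)(\partial_B\partial_\mu P)^*\;.
\]
Let $\theta'$ be a second set of generators and $A:=(DP)(\theta+\theta')$. By Taylor's formula in $\theta'$, the right side is the expectation of $AA^*$ in the state where all $\theta'$--modes are occupied. Lemma~\ref{lem:sub} with $t=\sqrt2$ gives $\norm A\leq C_m\norm{DP}$.
\end{proof}

\paragraph{Gaussian integration.} Let $\Sigma$ be an antisymmetric matrix with $\norm\Sigma\leq2$, and let $\Ebb_\Sigma$ integrate out some of the generators, called $\theta'$, with covariance $\Sigma$. This amounts to substituting $b_\mu+\sum_\nu\Sigma_{\nu\mu}b^*_\nu$ for $\theta'_\mu$ and taking the vacuum expectation in the $b$--modes. The substituted operators anticommute, so Lemma~\ref{lem:sub} gives
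\begin{equation}\label{eq:gauss}
\norm{\Ebb_\Sigma A}\leq C_m\norm A\;.
\end{equation}

\paragraph{Symbols.} Let $I:=\Lambda\times\{1,\dots,q\}\times\{+,-\}$. Let $(c_i)_{i\in I}$ list the operators $a^*_{x,s}$ and $a_{x,s}$, and put $J_{ij}:=\{c_i,c_j\}$. A \emph{symbol} is a polynomial $X$ in Grassmann generators $(\psi_i)_{i\in I}$. For a matrix $G$ with $G+G^\intercal=J$ and $\norm G\leq1$, the Wick ordered operator $\Op_G(X)$ is the $b$--vacuum expectation of $X(c+\eta)$, where $\eta_i:=b_i-\sum_jG_{ji}b_j^*$. For example, $\Op_G(\psi_i\psi_j)=c_ic_j-G_{ij}$. The operators $c_i+\eta_i$ anticommute, so for matrices of symbols
\begin{equation}\label{eq:quant}
\norm{\Op_G(A)}\leq C_m\norm A\;.
\end{equation}

We use two choices of $G$. For $G=J/2$ we get Weyl ordering, denoted $\Op$, and $X(0)$ is the normalized trace of $\Op(X)$. If $G$ is the two--point function of a Fermi sea, we get normal ordering of the operators $\qa^*,\qa$, denoted $\no X$. Wick's theorem gives
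\begin{equation}\label{eq:reorder}
\Op_G(X)=\Op_{G'}\big(\Ebb_{G'-G}X(\psi+\theta')\big)\;.
\end{equation}

Let $\Ebb_s$ integrate out $\theta',\theta''$ with $\Ebb_s\theta'_i\theta''_j=sJ_{ij}$ and $\Ebb_s\theta'_i\theta'_j=\Ebb_s\theta''_i\theta''_j=0$. For even $X,Y$, the Weyl symbols of $\Op(X)\Op(Y)$ and $\Op(Y)\Op(X)$ are $\Ebb_sX(\psi+\theta')Y(\psi+\theta'')$ at $s=\frac12$ and $s=-\frac12$. Hence their commutator has the Weyl symbol
\begin{equation}\label{eq:bracket}
-\int_{-1/2}^{1/2}\di s\;\Ebb_s\sum_{i,j}J_{ij}\,(\partial_iX)(\psi+\theta')\,(\partial_jY)(\psi+\theta'')\;.
\end{equation}
Its degree is at most $\deg X+\deg Y-2$. Similarly $[c_i,\Op(X)]=\Op\big(\sum_jJ_{ij}\partial_jX\big)$.

\section{Commutator Estimates}

We now define the norms. For $l=1,\dots,d$ let $\xi_l(x):=\frac L{2\pi}e^{2\pi ix_l/L}$, a periodic version of the position. Functions of $x$ act on $\mathbb C^I$ by multiplication. A Fourier multiplier acts as itself on the annihilation components and as its complex conjugate on the creation components. For $\eps\in[0,1]$, $y\in\Lambda$ and an $I\times I$ matrix $A$ over a Grassmann algebra, set
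\[
\rho_{\eps,y}(x):=\big(1+\eps^2|\xi(x)-\xi(y)|^2\big)^{1/2}\;,\qquad |A|_\eps:=\norm A+\eps\sum_{l=1}^d\norm{[\xi_l,A]}\;.
\]
The norm $|\cdot|_\eps$ is submultiplicative. For a multiplier $h$, the commutator $[\xi_l,h]$ is a difference quotient of $h$ times a unitary. We can write
\begin{equation}\label{eq:rho}
\rho_{\eps,y}=\rho_{\eps,y}^{-1}+\eps\sum_l\big(\xi_l-\xi_l(y)\big)\beta_l
\end{equation}
with functions $|\beta_l|\leq1$. Commuting $\xi_l-\xi_l(y)$ through $A$ then gives
\begin{equation}\label{eq:weight}
\norm{\rho_{\eps,y}^{-1}A\rho_{\eps,y}}\leq(d+1)|A|_\eps\;.
\end{equation}

A \emph{field} is a family $\Psi=(\Psi_i)_{i\in I}$ of odd elements of some finitely generated Grassmann algebra. With $D\Psi:=(\partial_\mu\Psi_i)_{i,\mu}$, its size is
\[
[\Psi]_\eps:=\max_{y\in\Lambda}\norm{\rho_{\eps,y}^{-1}D\Psi}\;.
\]
For an even symbol $X$ let $X'':=(\partial_i\partial_jX)_{i,j}$. This is an antisymmetric matrix with even, hence commuting, entries. We write
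\[
X=O_\eps(B)
\]
if the degree of $X$ is bounded by a constant and, for every $m$, we have $|X''(\Psi)|_\eps\leq C_mB$ for all fields of degree at most $m$ with $[\Psi]_\eps\leq1$. For an even operator the notation refers to its Weyl symbol. Constants may from now on depend on the bounds for the degrees.

Note that $O_\eps(B)$ implies $O_{\eps'}(B)$ for $\eps'\leq\eps$. Averaging over $\Psi\mapsto e^{i\vartheta}\Psi$ shows that the part $X_j$ of degree $j\geq2$ satisfies
\begin{equation}\label{eq:hom}
|X_j''(\Psi)|_\eps\leq C_mB\,[\Psi]_\eps^{\,j-2}
\end{equation}
for all fields of degree at most $m$.

The purpose of this section is the following lemma. A bound in a similar spirit, for commutators of a local spin Hamiltonian with operators of low degree, appears in \cite{Kuw16}.

\begin{lem}[Commutators]\label{lem:comm}
Let $A_1=O_\eps(B_1)$ and $A_2=O_\eps(B_2)$ be even operators. Then
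\[
[A_1,A_2]=O_\eps(B_1B_2)\;,\qquad\norm{[A_1,A_2]}\lesssim B_1B_2|\Lambda|\;,\qquad\norm{[A_1,a(f)]}\lesssim B_1\norm f\;.
\]
\end{lem}

Some simpler properties come first.

\begin{lem}[Basic Properties of the Norms]\label{lem:basic}
We have $V=O_1(1)$, and $\dG(g)=O_\eps(|g|_\eps)$ for every one--particle operator $g$. If $X=O_\eps(B)$, then the following hold.
\begin{enumerate}
\item[(a)] The symbol of $\Op_G(X)$ in any other ordering $G'$ is $O_\eps(B)$.
\item[(b)] If $U$ is a scalar matrix with $|U|_\eps\leq t$ and $t\geq1$, then $X(U\psi)=O_\eps(t^{\deg X}B)$.
\item[(c)] $\norm{\sum_if_i\partial_iX}\lesssim B\norm f$ and $\norm{\Op(X)-X(0)}\lesssim B|\Lambda|$.
\end{enumerate}
\end{lem}

\begin{proof}
The Hessian of $\dG(g)$ is constant, with blocks $\pm g$ and $\mp g^\intercal$. If $[\Psi]_1\leq1$, every row of $D\Psi$ has norm at most one, because $\rho_{1,x}(x)=1$. By Lemma~\ref{lem:odd}, $\norm{\Psi_i}\leq C_m$. Thus $V''(\Psi)$ is a matrix of finite range with bounded entries, and the Schur test gives $|V''(\Psi)|_1\leq C_m$.

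For (a), the new Hessian is $\Ebb_{G'-G}X''(\Psi+\theta')$ by \eqref{eq:reorder}, and $[\Psi+\theta']_\eps\leq2$. Use \eqref{eq:hom} and \eqref{eq:gauss}, noting that $\Ebb$ acts entrywise and so commutes with $[\xi_l,\cdot\,]$.

For (b), the new Hessian is $U^\intercal X''(U\Psi)U$, and $[U\Psi]_\eps\leq(d+1)t$ by \eqref{eq:weight}. Use \eqref{eq:hom}.

For (c), the field $\psi$ itself has $[\psi]_\eps\leq1$, so $\norm{X''(\psi)}\lesssim B$. The first bound is Lemma~\ref{lem:odd} applied to $\sum_if_i\partial_iX$. The second follows from the first, Euler's identity $X_j=j^{-1}\sum_i\psi_i\partial_iX_j$, and \eqref{eq:quant}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
Let $X,Y$ be the Weyl symbols of $A_1,A_2$, and let $[\Psi]_\eps\leq1$. The fields $\Psi_1:=\Psi+\theta'$ and $\Psi_2:=\Psi+\theta''$ have size at most $2$. Define the field $\Phi_i:=\sum_jJ_{ij}(\partial_jY)(\Psi_2)$. Differentiating the sum in \eqref{eq:bracket} twice and evaluating at $\Psi$ gives, up to signs, the two terms
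\[
X''(\Psi_1)\,J\,Y''(\Psi_2)\;,\qquad\frac{\di}{\di z}X''(\Psi_1+z\Phi)\Big|_{z=0}\;,
\]
and two more with the roles of $X$ and $Y$ exchanged. Here we used that even elements commute.

Since $J$ commutes with functions of $x$, the first term has $|\cdot|_\eps$--norm at most $C_mB_1B_2$. For the second, the chain rule gives $D\Phi=-JY''(\Psi_2)D\Psi_2$, so $[\Phi]_\eps\leq C_mB_2$ by \eqref{eq:weight}. Also $\deg\Phi\leq m\deg Y$. By \eqref{eq:hom}, $|X''(\Psi_1+z\Phi)|_\eps\leq C_mB_1$ on the circle $|z|=1/B_2$. Cauchy's estimate bounds the derivative by $C_mB_1B_2$. Together with \eqref{eq:gauss}, this proves the first claim.

Commutators have trace zero, so the second claim follows from Lemma~\ref{lem:basic}(c). The third follows from the same lemma, \eqref{eq:quant} and the formula for $[c_i,\Op(X)]$.
\end{proof}

\section{Restriction to a Shell Around the Fermi Surface}

In this section $h$ is a dispersion relation with $\norm{h-e}_\Lip\lesssim|\lambda|$. With the constant $K:=2(2\kappa)^{R+1}$ we define the cutoff
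\begin{equation}\label{eq:chi}
\chi:=\min\Big\{1,\Big(2-\frac{|h|}{K\eps'}\Big)_+\Big\}\;.
\end{equation}

\begin{lem}[Gain on Thin Shells]\label{lem:shell}
Let $1/L\leq\eps'\leq\eps\leq1$. If $X=O_\eps(B)$ has no terms of degree below four, then $X(\chi\psi)=O_{\eps'}(B\eps'/\eps)$.
\end{lem}

The gain comes from a lattice version of the trace estimate of \cite{Agm75}.

\begin{lem}[Counting and Trace Estimate]\label{lem:count}
For $t\geq1/L$, $0<\eps\leq1$ and $y\in\Lambda$,
\[
\#\{p\in\Lambda^*:|h(p)|\leq t\}\lesssim t|\Lambda|\;,\qquad\norm{\rho_{\eps,y}^{-1}\mathbf 1(|h|\leq t)}\lesssim(t/\eps)^{1/2}\;.
\]
\end{lem}

\begin{proof}
By the assumption on $e$ there are $c>0$ and finitely many cubes covering $\{|e|\leq2c\}$, on each of which $|\partial_le|\geq2c$ for some $l$. Both claims are trivial for $t\geq c$, so let $t<c$. For small $\lambda$ the cubes cover $\{|h|\leq t\}$. In each cube, $h$ is monotone with slope at least $c$ along the lattice lines in direction $l$. Hence $\{|h|\leq t\}$ is a disjoint union of boundedly many sets $\Delta$, each of which meets every line in its direction $l$ in at most $CtL$ points. This gives the first claim.

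For the second, bound $\rho_{\eps,y}^{-1}$ by $w(x_l):=(1+\eps^2|\xi_l(x)-\xi_l(y)|^2)^{-1/2}$. After Fourier transformation in the other coordinates, $w\mathbf 1_\Delta$ is a direct sum of one--dimensional operators. Each has squared Hilbert--Schmidt norm at most $Ct\sum_{x_l}w(x_l)^2\lesssim t/\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
Both $\chi$ and its difference quotients are supported in $\{|h|\leq C\eps'\}$, and the latter are bounded by $C/\eps'$. In particular $|\chi|_{\eps'}\lesssim1$. Inserting \eqref{eq:rho} for $\rho_{\eps',y}$ and using Lemma~\ref{lem:count},
\[
\norm{\rho_{\eps,y}^{-1}\chi\rho_{\eps',y}}\leq\norm{\rho_{\eps,y}^{-1}\chi}+\eps'\sum_l\Big(\norm{\rho_{\eps,y}^{-1}(\xi_l-\xi_l(y))}+\norm{\rho_{\eps,y}^{-1}[\chi,\xi_l]}\Big)\lesssim\Big(\frac{\eps'}\eps\Big)^{1/2}\;.
\]
Thus $[\Psi]_{\eps'}\leq1$ implies $[\chi\Psi]_\eps\lesssim(\eps'/\eps)^{1/2}$. The Hessian of $X(\chi\psi)$ at $\Psi$ is $\chi^\intercal X''(\chi\Psi)\chi$, and \eqref{eq:hom} with $j\geq4$ gives the claim.
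\end{proof}

\section{Gapped Number Operator}

Let $h$ and $\chi$ be as in the previous section, and let normal ordering refer to $F(h)$. Following \cite{BNPSS21}, we count only the excitations above a gap:
\[
\Ncal_t:=\sum_{p,s\colon|h(p)|>t}\qa^*_{p,s}\qa_{p,s}\;.
\]
Let $\bar\zeta,\zeta$ be the Grassmann variables corresponding to $\qa^*,\qa$; they are related to $\psi$ by a unitary matrix. The \emph{energy transfer} of a monomial in these variables is the sum of $|h(p)|$ over its creation variables minus the sum over its annihilation variables.

We call an even symbol $X$ \emph{resonant} if $\no X$ is self--adjoint, $\deg X\leq\kappa$, $X=O_0(u\eps')$, and all its monomials have energy transfer at most $\eps'$ in modulus. Resonant terms may be cut off outside the shell at the following cost.

\begin{lem}[Removing the Gapped Modes]\label{lem:gap}
Let $X$ and $Y$ be resonant and $\widetilde H:=\K(h)+\no X$. Then
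\[
\pm\,\no{Y-Y(\chi\psi)}\leq Cu\,\big(\widetilde H-\inf\widetilde H+u^R|\Lambda|\big)\;.
\]
\end{lem}

The proof uses the next estimate twice, once for $X$ and once for $Y$.

\begin{lem}[Bound by the Gapped Number Operator]\label{lem:gap0}
Let $Y$ be resonant and $t\geq2\eps'$. Let $0\leq\vartheta\leq1$ be a multiplier that equals $1$ on $\{|h|\leq t\}$. Then $\pm\,\no{Y-Y(\vartheta\psi)}\leq Cu\eps'\Ncal_{t/(2\kappa)}$.
\end{lem}

\begin{proof}
Let $Z:=Y-Y(\vartheta\psi)$, which is $O_0(u\eps')$ by Lemma~\ref{lem:basic}(b). Every monomial of $Z$ contains a variable of energy greater than $t$. Its energy transfer is at most $t/2$, so it also contains a variable of the opposite type with energy greater than $t/(2\kappa)$.

Let $P$ be the set of modes with $|h|>t/(2\kappa)$. Obtain $Z_{s,s'}$ from $Z$ by multiplying $\bar\zeta_i$ by $s$ and $\zeta_i$ by $s'$ for all $i\in P$. Then $Z_{0,s'}=Z_{s,0}=0$, and therefore
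\[
Z=\int_0^1\!\!\int_0^1\partial_s\partial_{s'}Z_{s,s'}\,\di s\,\di s'=\sum_{i,j\in P}\bar\zeta_iA_{ij}\zeta_j\;.
\]
Up to a sign and the unitary change of variables, $A$ is an average of blocks of $Z''(U\psi)$ with scalar matrices $\norm U\leq1$. Thus $\norm A\lesssim u\eps'$. By \eqref{eq:quant}, the same bound holds for the matrix $(\no{A_{ij}})_{i,j}$. Since $\no Z=\sum_{i,j\in P}\qa_i^*\,\no{A_{ij}}\,\qa_j$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $t\geq2\eps'$ and $\vartheta:=\mathbf 1(|h|\leq t)$. The operator $\K(\vartheta^2h)+\no{X(\vartheta\psi)}$, with the $\qa_{p,s}$ still those of $F(h)$, is even and involves only the modes with $|h|\leq t$. It has the same spectrum as the compression of $\widetilde H$ to the kernel of $\Ncal_t$, so it is bounded below by $\inf\widetilde H$. Subtracting it from $\widetilde H$ and using Lemma~\ref{lem:gap0} for $X$, we get
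\[
t\Ncal_t\leq\widetilde H-\inf\widetilde H+Cu\eps'\Ncal_{t/(2\kappa)}\;.
\]
Apply this with $t_j:=2\eps'(2\kappa)^j$ for $j=R,\dots,1$, and use $\Ncal_{t_0}\leq q|\Lambda|$. As $u$ is small,
\[
\eps'\Ncal_{t_R}\leq\widetilde H-\inf\widetilde H+Cu^R|\Lambda|\;.
\]
Finally apply Lemma~\ref{lem:gap0} to $Y$ with $\vartheta=\chi$ and $t=t_{R+1}=K\eps'$.
\end{proof}

\section{Approximate Bogoliubov Transformation}

We say that a Hamiltonian is \emph{of scale $\eps$} if it has the form
\begin{equation}\label{eq:scale}
\text{const}+\dG(h)+\sum_{r=1}^RX_r\;,\qquad\norm{h-e}_\Lip\lesssim|\lambda|\;,\qquad X_r=O_\eps\big(|\lambda|\eps u^{r-1}\big)\;,
\end{equation}
where $X_r$ is self--adjoint, symmetric and of degree at most $2r+2$. For non--negative operators we write
\[
A\approx B\qquad\text{if}\qquad\pm(A-B)\leq Cu\big(B+\delta^2|\Lambda|\big)\;.
\]
Since $u$ is small, this relation is symmetric and transitive up to a change of $C$. It is preserved when both sides are conjugated by a unitary. The following lemma is one step of the iteration.

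\begin{lem}[Lowering the Scale]\label{lem:step}
Let $H'$ be of scale $\eps\leq1$, and assume $\eps':=\eps/\sigma\geq1/L$. Then there are a symmetric anti--self--adjoint operator $S=O_\eps(u)$ and a Hamiltonian $H''$ of scale $\eps'$ such that
\[
e^{-S}(H'-\inf H')e^S\approx H''-\inf H''\;.
\]
The new implicit constants depend only on those of $H'$ and on $d,q,e,M,\alpha$.
\end{lem}

\begin{proof}
Write $H'$ as in \eqref{eq:scale}. We may drop the constant.

\paragraph{Time averages.} Fix a real even Schwartz function $\phi$ with $\int\phi=1$ and Fourier transform supported in $[-1,1]$. Filters of this kind are familiar from quasi--adiabatic continuation \cite{HW05}. With $Y(t):=e^{it\dG(h)}Ye^{-it\dG(h)}$, define
\[
\Rcal Y:=\int\eps'\phi(\eps't)\,Y(t)\,\di t\;,\qquad\Scal Y:=i\int\eps'\phi(\eps't)\int_0^tY(s)\,\di s\,\di t\;.
\]
Then $[\dG(h),\Scal Y]=\Rcal Y-Y$. If $Y$ is self--adjoint and symmetric, so are $\Rcal Y$ and $i\Scal Y$.

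In Weyl ordering and in normal ordering, passing from $Y$ to $Y(t)$ substitutes $U_t\psi$ for $\psi$ in the symbol, where $U_t$ is the multiplier $e^{-ith}$. In particular, all monomials of the normal ordered symbol of $\Rcal Y$ have energy transfer at most $\eps'$ in modulus. Since $|U_t|_\eps\lesssim1+\eps|t|$, Lemma~\ref{lem:basic}(b) shows that for $Y=O_\eps(B)$ of degree at most $\kappa$,
\begin{equation}\label{eq:RS}
\Rcal Y=O_\eps(\sigma^\kappa B)\;,\qquad\Scal Y=O_\eps(\sigma^{\kappa+1}B/\eps)\;.
\end{equation}

\paragraph{The generator.} We construct $S=\sum_{r=1}^RS_r$ and write $\ad A:=[A,S]$. Give $\dG(h)$ the order $0$, and give $X_r$ and $S_r$ the order $r$. For $1\leq r\leq R$, the terms of order $r$ in $\sum_j\ad^j(H')/j!$ add up to $[\dG(h),S_r]+Y_r$, where $Y_r$ involves only $S_1,\dots,S_{r-1}$. We define recursively $S_r:=\Scal Y_r$, so that these terms add up to $\Rcal Y_r$.

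We claim that $Y_r$ is self--adjoint, symmetric, of degree at most $2r+2$, and
\begin{equation}\label{eq:ind}
Y_r=O_\eps\big(|\lambda|\eps u^{r-1}\big)\;,\qquad S_r=O_\eps\big(\sigma^{-\kappa}u^r\big)\;.
\end{equation}
The second bound follows from the first by \eqref{eq:RS} and \eqref{eq:par}. We have $Y_1=X_1$. For $r>1$, the difference $Y_r-X_r$ is a linear combination of nested commutators. The innermost entry of each is $X_s$ or $[\dG(h),S_s]=\Rcal Y_s-Y_s$, for some $s<r$. By induction and \eqref{eq:RS}, this entry is $O_\eps(\sigma^\kappa|\lambda|\eps u^{s-1})$. It is commuted with at least one $S_{r_i}$, and the $r_i$ add up to $r-s$. By Lemma~\ref{lem:comm}, each such commutator gives a factor $\sigma^{-\kappa}u^{r_i}$, and by \eqref{eq:bracket} it raises the degree by at most $2r_i$. This proves the claim.

\paragraph{Truncation.} Since $e^{tS}$ is unitary, Taylor's formula gives
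\[
\Big\lVert e^{-S}H'e^S-\sum_{j=0}^R\frac{\ad^j(H')}{j!}\Big\rVert\leq\norm{\ad^{R+1}(H')}\;.
\]
The operator on the right, and the terms of order greater than $R$ in the sum on the left, consist of boundedly many nested commutators of the kind just estimated. By Lemma~\ref{lem:comm}, each has norm at most $C|\lambda|u^R|\Lambda|\leq Cu\delta^2|\Lambda|$. Hence
\begin{equation}\label{eq:trunc}
e^{-S}(H'-\inf H')e^S\approx\widetilde H-\inf\widetilde H\;,\qquad\widetilde H:=\dG(h)+\sum_{r=1}^R\Rcal Y_r\;.
\end{equation}

\paragraph{The new Hamiltonian.} Let $y_r$ be the symbol of $Y_r$ in normal ordering with respect to $F(h)$. By Lemma~\ref{lem:basic}(a) and \eqref{eq:hom}, its homogeneous parts obey the first bound in \eqref{eq:ind}. They are also symmetric, because the Fermi sea is invariant.

By symmetry, the parts of degree at most two of $\sum_r\no{y_r}$ add up to $\text{const}+\dG(h_1)$ for a real multiplier $h_1$. This operator is unchanged by $\Rcal$. Its Hessian is constant, so $|h_1|_\eps\lesssim|\lambda|\eps$, and therefore $\norm{h_1}_\Lip\lesssim|\lambda|$.

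Let $z_r$ be the part of $y_r$ of degree at least four. With $\chi$ from \eqref{eq:chi}, set
\[
X_r':=\int\eps'\phi(\eps't)\,\no{z_r(\chi U_t\psi)}\,\di t\;,\qquad H'':=\text{const}+\dG(h+h_1)+\sum_{r=1}^RX_r'\;,
\]
with the constant just found. Lemma~\ref{lem:shell} gives $z_r(\chi\psi)=O_{\eps'}(|\lambda|\eps'u^{r-1})$. The substitution of $U_t\psi$ now costs only $C(1+\eps'|t|)^\kappa$, whose integral against $\eps'|\phi(\eps't)|$ is bounded. Thus no power of $\sigma$ is lost. By Lemma~\ref{lem:basic}(a), $X_r'=O_{\eps'}(|\lambda|\eps'u^{r-1})$, and $H''$ is of scale $\eps'$.

\paragraph{Comparison.} Let $X$ be the normal ordered symbol of $\sum_r\Rcal Y_r$, and let $Y$ be its part of degree at least four. By \eqref{eq:RS} both are $O_\eps(\sigma^\kappa|\lambda|\eps)$. Since $\sigma^\kappa|\lambda|\eps\leq u\eps'$, both are resonant. Moreover $\widetilde H-H''=\no{Y-Y(\chi\psi)}$, so Lemma~\ref{lem:gap} yields
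\[
\pm(\widetilde H-H'')\leq Cu\big(\widetilde H-\inf\widetilde H+\delta^2|\Lambda|\big)\;.
\]
As $Cu<1$, this implies $|\inf H''-\inf\widetilde H|\leq Cu\delta^2|\Lambda|$, and then $H''-\inf H''\approx\widetilde H-\inf\widetilde H$. Together with \eqref{eq:trunc}, this proves the lemma.
\end{proof}

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:basic}, $H$ is of scale $1$, with $h=e$, $X_1=\lambda V$ and all other $X_r=0$. We apply Lemma~\ref{lem:step} $n_*:=2MN$ times. This is allowed because $\sigma^{-n_*}=\delta^2\geq1/L$. From now on $S^{(0)},\dots,S^{(n_*-1)}$ denote the generators of the successive steps; each is $O_0(u)$. Set
\[
W:=e^{S^{(0)}}\cdots e^{S^{(n_*-1)}}\;.
\]

The last Hamiltonian is of scale $\delta^2$, and we let $e_*$ be its dispersion relation. By Lemma~\ref{lem:basic}(c), it differs from $\text{const}+\dG(e_*)$ by at most $C|\lambda|\delta^2|\Lambda|$ in norm. Since $n_*$ does not depend on $\lambda$ or $L$, we conclude that
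\begin{equation}\label{eq:final1}
W^*(H-E)W\approx\K\;.
\end{equation}
By unitarity and Lemma~\ref{lem:comm},
\begin{equation}\label{eq:final2}
\norm{W^*a(f)W-a(f)}\leq\sum_n\norm{[S^{(n)},a(f)]}\lesssim u\norm f\;.
\end{equation}
By \eqref{eq:par}, $Cu\leq|\lambda|^{1-\alpha}$ for small $\lambda$. This gives \eqref{eq:main} and \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $\tilde\omega_t(A):=\omega_t(WAW^*)$. Conservation of energy and \eqref{eq:final1} give
\begin{equation}\label{eq:energy}
\tilde\omega_t(\K)\lesssim T^2|\Lambda|\qquad\text{for all }t\;.
\end{equation}

\paragraph{Polynomial approximation of the transformation.} An extensive error that is small in norm need not have small commutators. We therefore replace conjugation by $W$ with a truncated series. With $\ad_nA:=[A,S^{(n)}]$, let
\[
\tau_n^\pm:=\sum_{j=0}^R\frac{(\pm\ad_n)^j}{j!}\;,\qquad\tau^+:=\tau^+_{n_*-1}\cdots\tau_0^+\;,\qquad\tau^-:=\tau_0^-\cdots\tau^-_{n_*-1}\;.
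\]
Let $A,B=O_0(1)$. By Lemma~\ref{lem:comm}, $\tau^\pm A=O_0(1)$. Taylor's formula in each step gives
\begin{equation}\label{eq:tau1}
\norm{W^*AW-\tau^+A}+\norm{WAW^*-\tau^-A}\lesssim u^{R+1}|\Lambda|\leq u\delta^2|\Lambda|\;.
\end{equation}

The identity $[A,e^{-\ad_n}B]=e^{-\ad_n}[e^{\ad_n}A,B]$ holds order by order in $S^{(n)}$. Hence $[A,\tau_n^-B]-\tau_n^-[\tau_n^+A,B]$ is a finite combination of nested commutators with more than $R$ factors $S^{(n)}$. Applying further maps $\tau^-_{n'}$ preserves this form. Going through the steps one at a time and using Lemma~\ref{lem:comm}, we get
\begin{equation}\label{eq:tau2}
\norm{[A,\tau^-B]-\tau^-[\tau^+A,B]}\lesssim u\delta^2|\Lambda|\;.
\end{equation}

Since $H=O_0(1)$ and $\K=O_0(1)$, the operator $Z:=\tau^+H-E-\K$ is $O_0(1)$. In particular its degree is bounded by a constant $m_0$. By \eqref{eq:final1} and \eqref{eq:tau1},
\begin{equation}\label{eq:Z}
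\pm Z\leq Cu\big(\K+\delta^2|\Lambda|\big)\;.
\end{equation}

\paragraph{Rate of change.} Let $g=\Pi_Tg\Pi_T$ be self--adjoint with $\norm g\leq1$. Put $g_t:=e^{-ite_*}ge^{ite_*}$ and $Q_t:=\dG(g_t)$. Then $Q_t=O_0(1)$ uniformly in $t$, and $\partial_tQ_t=-i[\K,Q_t]$. By \eqref{eq:tau2} and then \eqref{eq:tau1},
\begin{equation}\label{eq:rate}
\frac{\di}{\di t}\omega_t(\tau^-Q_t)=i\omega_t\big([H,\tau^-Q_t]-\tau^-[\K,Q_t]\big)=i\tilde\omega_t\big([Z,Q_t]\big)+\Ocal(u\delta^2|\Lambda|)\;.
\end{equation}

Fix $t$ and consider $\Xi(s):=\tilde\omega_t(e^{isQ_t}Ze^{-isQ_t})$ for $s\in\mathbb R$. Expanding $Z$ in an eigenbasis of $g_t$ shows that $\Xi$ is a finite sum of exponentials with frequencies in $[-m_0,m_0]$. Bernstein's inequality \cite[Chapter 11]{Boa54} states that such a function satisfies $|\Xi'(0)|\leq m_0\sup_s|\Xi(s)|$.

The operator $Q_t$ involves only the modes in the shell. By Lemma~\ref{lem:count}, their contribution to $\K$ has norm at most $CT^2|\Lambda|$. Thus $e^{isQ_t}\K e^{-isQ_t}\leq\K+CT^2|\Lambda|$. With \eqref{eq:Z}, \eqref{eq:energy} and $\delta\leq T$, we obtain $\sup_s|\Xi(s)|\lesssim uT^2|\Lambda|$. Since $|\Xi'(0)|=|\tilde\omega_t([Z,Q_t])|$, integration of \eqref{eq:rate} gives
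\[
|\omega_t(\tau^-Q_t)-\omega_0(\tau^-Q_0)|\lesssim uT^2|t|\,|\Lambda|\;.
\]

\paragraph{Return to the original fermions.} By Lemma~\ref{lem:count}, $Q_t$ is a sum of at most $CT|\Lambda|$ operators $a^*(f)a(f)$ with $\norm f\leq1$ and coefficients in $[-1,1]$. So \eqref{eq:final2} and \eqref{eq:tau1} give $\norm{\tau^-Q_t-Q_t}\lesssim uT|\Lambda|$. Altogether
\[
|\Tr g_t\gamma_t-\Tr g\gamma_0|\lesssim u(1+T|t|)\,T|\Lambda|\;.
\]
Taking the supremum over $g$ proves \eqref{eq:dyn} for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (a), test \eqref{eq:dyn} with the operator $g$ for which $\dG(g)=\sum_{p,s}\varphi(p)\hat a^*_{p+k,s}\hat a_{p,s}$. This gives the claim with $e_*(p+k)-e_*(p)$ in place of $k\cdot\nabla e(p)$. The two differ by at most $C(|\lambda||k|+|k|^2)\lesssim|\lambda|T$, and the sum has at most $CT|\Lambda|$ terms.

For (b), let $\Ncal:=\sum_{p,s}\qa^*_{p,s}\qa_{p,s}$ count the excitations of $F$. Lemma~\ref{lem:count} gives $\Ncal\leq T^{-1}\K+CT|\Lambda|$, so $\tilde\omega_t(\Ncal)\lesssim T|\Lambda|$ by \eqref{eq:energy}. The particle number commutes with $W$, and it differs from $q|F|$ by an operator lying between $-\Ncal$ and $\Ncal$. This proves the first bound. By \eqref{eq:close},
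\[
\big|\omega_t(\hat a^*_{p,s}\hat a_{p,s})-\mathbf 1_F(p)\big|=\omega_t(\qa^*_{p,s}\qa_{p,s})\leq2\tilde\omega_t(\qa^*_{p,s}\qa_{p,s})+2|\lambda|^{2-2\alpha}\;,
\]
and summation over $p$ and $s$ proves the second.
\end{proof}

\begin{thebibliography}{BNPSS22}
\small
\bibitem[ABDG22]{ABDG22} S.~Albeverio, L.~Borasi, F.~C.~De Vecchi, and M.~Gubinelli. Grassmannian stochastic analysis and the stochastic quantization of Euclidean fermions. \emph{Probab. Theory Related Fields} 183 (2022).
\bibitem[Agm75]{Agm75} S.~Agmon. Spectral properties of Schr\"odinger operators and scattering theory. \emph{Ann. Scuola Norm. Sup. Pisa} 2 (1975).
\bibitem[Bel62]{Bel62} J.~S.~Bell. On a conjecture of C.~N.~Yang. \emph{Phys. Lett.} 2 (1962).
\bibitem[BGM06]{BGM06} G.~Benfatto, A.~Giuliani, and V.~Mastropietro. Fermi liquid behavior in the 2D Hubbard model at low temperatures. \emph{Ann. Henri Poincar\'e} 7 (2006).
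\bibitem[BLPS26]{BLPS26} N.~Benedikter, S.~Lill, M.~Porta, and B.~Schlein. Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit. arXiv:2610.25262.
\bibitem[BNPSS21]{BNPSS21} N.~Benedikter, P.~T.~Nam, M.~Porta, B.~Schlein, and R.~Seiringer. Correlation energy of a weakly interacting Fermi gas. \emph{Invent. Math.} 225 (2021).
\bibitem[BNPSS22]{BNPSS22} N.~Benedikter, P.~T.~Nam, M.~Porta, B.~Schlein, and R.~Seiringer. Bosonization of fermionic many-body dynamics. \emph{Ann. Henri Poincar\'e} 23 (2022).
\bibitem[Boa54]{Boa54} R.~P.~Boas. \emph{Entire Functions}. Academic Press, 1954.
\bibitem[BR23]{BR23} V.~Bach and R.~Rauch. On relative bounds for interacting Fermion operators. \emph{Doc. Math.} 28 (2023).
\bibitem[CHN23]{CHN23} M.~R.~Christiansen, C.~Hainzl, and P.~T.~Nam. The random phase approximation for interacting Fermi gases in the mean-field regime. \emph{Forum Math. Pi} 11 (2023).
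\bibitem[CHN24]{CHN24} M.~R.~Christiansen, C.~Hainzl, and P.~T.~Nam. The correlation energy of the electron gas in the mean-field regime. arXiv:2405.01386.
\bibitem[DMR01]{DMR01} M.~Disertori, J.~Magnen, and V.~Rivasseau. Interacting Fermi liquid in three dimensions at finite temperature. Part I: Convergent contributions. \emph{Ann. Henri Poincar\'e} 2 (2001).
\bibitem[DR00]{DR00} M.~Disertori and V.~Rivasseau. Interacting Fermi liquid in two dimensions at finite temperature, Parts I and II. \emph{Commun. Math. Phys.} 215 (2000).
\bibitem[ESY04]{ESY04} L.~Erd\H{o}s, M.~Salmhofer, and H.-T.~Yau. On the quantum Boltzmann equation. \emph{J. Stat. Phys.} 116 (2004).
\bibitem[FKT04]{FKT04} J.~Feldman, H.~Kn\"orrer, and E.~Trubowitz. A two dimensional Fermi liquid. Part 1: Overview. \emph{Commun. Math. Phys.} 247 (2004).
\bibitem[FPS23]{FPS23} L.~Fresta, M.~Porta, and B.~Schlein. Effective dynamics of extended Fermi gases in the high-density regime. \emph{Commun. Math. Phys.} 401 (2023).
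\bibitem[FST96]{FST96} J.~Feldman, M.~Salmhofer, and E.~Trubowitz. Perturbation theory around nonnested Fermi surfaces. I. \emph{J. Stat. Phys.} 84 (1996).
\bibitem[GLMP24]{GLMP24} R.~L.~Greenblatt, M.~Lange, G.~Marcelli, and M.~Porta. Adiabatic evolution of low-temperature many-body systems. \emph{Commun. Math. Phys.} 405 (2024).
\bibitem[GW93]{GW93} S.~D.~G{\l}azek and K.~G.~Wilson. Renormalization of Hamiltonians. \emph{Phys. Rev. D} 48 (1993).
\bibitem[HW05]{HW05} M.~B.~Hastings and X.-G.~Wen. Quasiadiabatic continuation of quantum states. \emph{Phys. Rev. B} 72 (2005).
\bibitem[KL65]{KL65} W.~Kohn and J.~M.~Luttinger. New mechanism for superconductivity. \emph{Phys. Rev. Lett.} 15 (1965).
\bibitem[Kuw16]{Kuw16} T.~Kuwahara. Exponential bound on information spreading induced by quantum many-body dynamics with long-range interactions. \emph{New J. Phys.} 18 (2016).
\bibitem[Lan57]{Lan57} L.~D.~Landau. The theory of a Fermi liquid. \emph{Sov. Phys. JETP} 3 (1957).
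\bibitem[LS09]{LS09} J.~Lukkarinen and H.~Spohn. Not to normal order---notes on the kinetic limit for weakly interacting quantum fluids. \emph{J. Stat. Phys.} 134 (2009).
\bibitem[Lut60]{Lut60} J.~M.~Luttinger. Fermi surface and some simple equilibrium properties of a system of interacting fermions. \emph{Phys. Rev.} 119 (1960).
\bibitem[TK25]{TK25} P.-L.~Taillat and H.~Kurkjian. A low-energy effective Hamiltonian for Landau quasiparticles: I. arXiv:2511.15938.
\bibitem[Umk26]{Umk26} Slow umklapp and emergent continuous translation symmetry in low-density states of interacting fermions. arXiv:2612.15863.
\bibitem[Weg94]{Weg94} F.~Wegner. Flow-equations for Hamiltonians. \emph{Ann. Physik} 3 (1994).
\end{thebibliography}

\end{document}
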